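\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Wz}{W^{1,p}_0(\Omega)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Existence via an inequality for supersolutions]{Existence of positive solutions of superlinear elliptic equations via an inequality for supersolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for $-\Delta_p u=f(u)$ has a positive solution in every bounded Lipschitz domain, provided that $f$ is subcritical and that $f(s)/s^{p-1}$ lies below the first eigenvalue near zero and above it near infinity. We need no Ambrosetti--Rabinowitz condition, no monotonicity of $f$ and no convexity of the domain. The proof rests on an inequality of Pohozaev type which bounds the Dirichlet energy by the action. It holds for all nonnegative supersolutions, with no upper bound on the growth of $f$, and it also shows that extremal solutions have finite energy. Finally, we show that a priori bounds can fail under the hypotheses of the existence theorem.
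\end{abstract}

\maketitle

\section{Introduction}

A basic question about the equation
\begin{equation}\label{princ}
-\Delta_p u=f(u,x),\qquad \Delta_pu:=\operatorname{div}(|Du|^{p-2}Du),
\end{equation}
is how much one must know about $f$ in order to decide whether it has positive solutions. For supersolutions in exterior domains, Armstrong and Sirakov \cite{AS} found that very little is needed: the size of $f(s,x)$ near $s=0$ or $s=\infty$ already yields sharp nonexistence theorems. One of the main uses of such theorems is to produce solutions of Dirichlet problems, of which the model case is
\begin{equation}\label{model}
-\Delta u=f(u),\quad u>0\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega .
\end{equation}
Here the known results assume something about the shape of $f$ or of $\Omega$, in addition to the size of $f$. Whether these additional assumptions are needed is a question that goes back to de Figueiredo, Lions and Nussbaum \cite{DLN} and to the survey of Lions \cite{L}, both from 1982.

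\medskip

In this paper we show that, for existence, they are not. Consider \eqref{model} in dimension $n\ge3$, and let $\lambda_1$ be the first Dirichlet eigenvalue of $\Omega$. Suppose only that $f$ is continuous and that
\begin{equation}\label{modelf}
\begin{gathered}
-\infty<\liminf_{s\searrow0}\frac{f(s)}{s}\le\limsup_{s\searrow0}\frac{f(s)}{s}<\lambda_1<\liminf_{s\to\infty}\frac{f(s)}{s},\\
\lim_{s\to\infty}s^{-(n+2)/(n-2)}f(s)=0 .
\end{gathered}
\end{equation}
We prove that \emph{\eqref{model} has a solution in every bounded Lipschitz domain}. To our knowledge this is new even for smooth domains, when they are not convex. The corresponding statement holds for every $p>1$, and for a class of nonlinearities depending on $x$; see Theorem~\ref{exist}.

The reason is a property of supersolutions. Let
\[
F(s,x):=\int_0^sf(t,x)\,dt,\qquad I(u):=\frac1p\int_\Omega|Du|^p\,dx-\int_\Omega F(u,x)\,dx .
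\]
We call $I(u)$ the \emph{action} of $u$. For $f=f(s)$, our main estimate (Theorem~\ref{main}) reads as follows.

\medskip

{\it Suppose that $\liminf_{s\to\infty}s^{1-p}f(s)$ exceeds the first eigenvalue of $-\Delta_p$ in $\Omega$. Then every nonnegative $u\in\Wz$ with $-\Delta_pu\ge f(u)$ satisfies}
\begin{equation}\label{intro-ineq}
\int_\Omega|Du|^p\,dx\le C_1I(u)+C_2 .
\end{equation}

\noindent For solutions, \eqref{intro-ineq} is what the Ambrosetti--Rabinowitz condition is designed to give. It turns out to follow from positivity. Since no upper bound on $f$ is involved, it also shows that the extremal solution of a problem of Gelfand type belongs to $\Wz$, for every nondecreasing superlinear nonlinearity and every Lipschitz domain (Theorem~\ref{extremal}).

The proof has three ingredients:
\begin{enumerate}
\item[(a)] a bound on the infimum of a supersolution, together with the weak Harnack inequality, shows as in \cite{AS} that its high level sets have uniformly small measure;
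\item[(b)] the intervals cut from the level sets by parallel lines can be stretched, in a way that raises the function and increases the Dirichlet energy at a smaller relative rate than the volume;
\item[(c)] a set of small measure meets most lines through any given point in a short set, so the error made in localizing (b) is small on average over directions.
\end{enumerate}

The action cannot be removed from \eqref{intro-ineq}. In fact, \eqref{modelf} does not imply an a priori bound for the solutions of \eqref{model}, even in a ball. Such bounds can fail as soon as $f$ is allowed to grow faster than $s^{n/(n-2)}$, the critical power of \cite{AS}, by any unbounded factor (Theorem~\ref{nobound}).

\medskip

We next review earlier work. Ambrosetti and Rabinowitz \cite{AR} solved \eqref{model} under the condition $0<qF(s)\le sf(s)$ for large $s$, with $q>2$. This has since been replaced by weaker structural conditions, such as nonquadraticity \cite{CM} or a form of monotonicity of $sf(s)-2F(s)$ \cite{J,MS,LY}. Without any of them, Struwe's monotonicity trick \cite{St,J} gives solutions of $-\Delta u=\mu f(u)$ for almost every $\mu$; see \cite{SZ,MS}.

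A second approach is through a priori bounds. These are known when $f$ has slow growth \cite{BT,Si}, or is asymptotic to a subcritical power \cite{GS}. For recent results under regular variation we refer to Quittner and Souplet \cite{QS}. In \cite{DLN} they are proved when $\Omega$ is convex or $s^{-(n+2)/(n-2)}f(s)$ is nonincreasing, under a further condition of Pohozaev type which was conjectured there to be unnecessary; see also \cite{CP}. Theorem~\ref{nobound} shows that some such condition is necessary. When $p=2$, $f=f(s)$ is locally Lipschitz and $\Omega$ is smooth and convex, moving planes and the Pohozaev identity give \eqref{intro-ineq} for solutions. We claim no novelty for our conclusions about solutions in that case.

Brezis and V\'azquez \cite{BV} asked whether the extremal solution always lies in $H^1_0$. Nedev \cite{N} proved this in convex domains, by combining the Pohozaev identity with the sign of the action, and we borrow this use of the action. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} answered the question for convex $f$ in $C^3$ domains. For the $p$-Laplacian see \cite{CS,CMS}; the global results of \cite{CMS} concern strictly convex domains.

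The stretching in (b) is a variant of the rising sun construction of Riesz \cite{R}. The idea of testing an equation with a deformation of the one-dimensional sections of level sets comes from Brock's continuous Steiner symmetrization \cite{B}. Intervals in level sets are also used to localize a virial identity in the recent preprint \cite{O} on the Lane--Emden conjecture. Our method needs the divergence structure, and it says nothing about the Isaacs operators treated in \cite{AS}.

\medskip

Section~\ref{simple} explains the idea in a symmetric situation. Section~\ref{prelim} contains two lemmas on supersolutions and the stretching construction. We prove \eqref{intro-ineq} in Section~\ref{energy} and apply it in Section~\ref{appl}. The counterexample is in Section~\ref{counter}.

\section{A simple symmetric case}\label{simple}

The Pohozaev identity comes from a dilation. If a dilation raises the function, then half of the identity survives for supersolutions.

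\begin{prop}\label{toy}
Let $n\ge3$ and let $f\ge0$ be continuous. Suppose that $u\in C^2(\R^n)$ is positive, tends to zero at infinity, has $Du\in L^2(\R^n)$, and satisfies $-\Delta u\ge f(u)$ and $x_1u_{x_1}\le0$. Then
\[
\int_{\R^n}F(u)\,dx\le\frac12\int_{\R^n}|Du|^2\,dx-\int_{\R^n}u_{x_1}^2\,dx .
\]
\end{prop}

\begin{proof}
The function $w_\ep(x):=u(x_1/(1+\ep),x')$ satisfies $w_\ep\ge u$. By convexity and the differential inequality,
\[
\int f(u)(w_\ep-u)\le\frac12\int|Dw_\ep|^2-\frac12\int|Du|^2=\frac\ep2\int|D_{x'}u|^2-\frac{\ep}{2(1+\ep)}\int u_{x_1}^2 .
\]
Divide by $\ep$ and apply Fatou's lemma. The left side is bounded below in the limit by $\int f(u)|x_1u_{x_1}|$, which equals $\int F(u)$.
\end{proof}

Thus the action controls $\int u_{x_1}^2$. Without symmetry, a level set meets a line in several intervals, and we would like to lengthen each of them by the factor $1+\ep$. Doing this independently creates too much energy where two intervals merge. We will instead let each interval pass its excess length on to the next one. We will also stretch in one direction only, away from the boundary, and limit the distance over which the excess is carried.

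\section{Preliminaries}\label{prelim}

From now on $n\ge2$, $1<p<\infty$, and $\Omega\subset\R^n$ is a bounded Lipschitz domain. Functions in $\Wz$ are extended by zero, and $\lambda_1$ is the infimum of $\int|D\varphi|^p/\int|\varphi|^p$ over $\Wz\setminus\{0\}$.

\subsection{Two properties of supersolutions}
We assume in this subsection that
\begin{enumerate}
\item[(f1)] $f:[0,\infty)\times\overline\Omega\to\R$ is continuous, and $f(s,x)\ge\lambda s^{p-1}-K$ for some constants $\lambda>\lambda_1$ and $K\ge0$.
\end{enumerate}
By a \emph{supersolution} we mean a nonnegative $u\in\Wz$ such that $f(u,x)\in L^1_{\rm loc}(\Omega)$ and
\begin{equation}\label{weak}
\int_\Omega|Du|^{p-2}Du\cdot D\varphi\,dx\ge\int_\Omega f(u,x)\varphi\,dx
\end{equation}
for all nonnegative $\varphi\in C_0^\infty(\Omega)$. Since $f\ge-K$, Fatou's lemma extends \eqref{weak} to all nonnegative $\varphi\in\Wz$. In particular $f(u,x)+K$ is a nonnegative function which defines a bounded functional on $\Wz$.

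\begin{lem}\label{measure}
For each $\kappa>0$ there is $T=T(\kappa,\Omega,p,\lambda,K)$ such that $|\{u\ge T\}|\le\kappa$ for every supersolution $u$.
\end{lem}

\begin{proof}
Fix $\lambda'\in(\lambda_1,\lambda)$, and $s_0>0$ such that $\lambda s^{p-1}-K\ge\lambda's^{p-1}$ for $s\ge s_0$. Choose a nonnegative $\varphi\in C_0^\infty(\Omega)$ with $\int|D\varphi|^p<\lambda'\int\varphi^p$, and a smooth domain $\Omega'\Subset\Omega$ which contains $\supp\varphi$ and has $|\Omega\setminus\Omega'|\le\kappa/2$.

If $u\ge s_0$ in $\Omega'$, we may test \eqref{weak} with $\varphi^pu^{1-p}$. Young's inequality then gives $\lambda'\int\varphi^p\le\int|D\varphi|^p$, which is false. Hence $\operatorname{ess\,inf}_{\Omega'}u\le s_0$. Since $-\Delta_pu\ge-K$, the weak Harnack inequality \cite{T} gives $\gamma>0$ and $C$ such that
\[
\Big(\int_{\Omega'}u^\gamma\,dx\Big)^{1/\gamma}\le C\big(s_0+K^{1/(p-1)}\big).
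\]
We conclude by Chebyshev's inequality.
\end{proof}

A supersolution may carry a great deal of energy at low levels. The next lemma removes it.

\begin{lem}\label{lower}
Let $u$ be a supersolution and $L>0$. Set $g(t,x):=f(t,x)+K$ for $t\ge L$, and $g(t,x):=0$ for $t<L$. Then there is $v\in\Wz$ such that $0\le v\le u$, $v=u$ on $\{u\ge L\}$, and
\begin{gather}
-\Delta_pv\ge g(v,x)-K\quad\mbox{in }\Omega,\label{low1}\\
\int_\Omega|Dv|^p\le\int_\Omega|Du|^p+pKL|\Omega|,\label{low2}\\
\int_{\{v<T\}}|Dv|^p\le\frac TL\int_\Omega|Dv|^p\quad\mbox{for }0<T<L.\label{low3}
\end{gather}
\end{lem}

\begin{proof}
Let $A:=\{u\ge L\}$ and $h:=g(u,x)-K$, so that $-K\le h\le f(u,x)$. Let $v$ minimize $\frac1p\int|Dz|^p-\int hz$ among the functions $z\in\Wz$ with $z\ge u\mathbf 1_A$ a.e. For all such $z$,
\begin{equation}\label{vi}
\int|Dv|^{p-2}Dv\cdot D(z-v)\ge\int h(z-v).
\end{equation}
In particular $-\Delta_pv\ge h$. Take $z=\min\{u,v\}$ in \eqref{vi} and $\varphi=(v-u)_+$ in \eqref{weak}. The strict monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ gives $v\le u$. Hence $v=u$ on $A$ and $v<L$ elsewhere, so $h=g(v,x)-K$. This proves \eqref{low1}. Comparing the values of the functional at $v$ and at $u$ gives \eqref{low2}.

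Finally, let $\gamma(s):=\min\{s,T\}-\frac TL\min\{s,L\}$. Then $0\le\gamma(s)\le s$, and $\gamma(s)=0$ for $s\ge L$. We may therefore take $z=v-\gamma(v)$ in \eqref{vi}. We obtain $\int\gamma'(v)|Dv|^p\le-K\int\gamma(v)\le0$, which implies \eqref{low3}.
\end{proof}

\subsection{Stretching level sets along lines}
No equation is involved in this subsection. Let $\chi\in C^1_0(\R^n)$ with $0\le\chi\le1$, let $e$ be a unit vector, and let $0<\delta\le1$. We call $(\chi,e,\delta)$ \emph{admissible} if
\begin{equation}\label{adm}
x\in\Omega\ \mbox{ and }\ \dist(x,\supp\chi)\le\delta\quad\mbox{imply}\quad[x,x+\delta e]\subset\Omega .
\end{equation}
We write $x=(s,y)$, where $s=x\cdot e$ and $y\in e^\perp$, and denote by $D'$ the gradient in $y$. By a \emph{line} we mean a line parallel to $e$, and we often omit $y$ from the notation.

Let $v\in\Wz$ be nonnegative. We choose a representative which is absolutely continuous on almost every line, and put
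\[
\ell_e(t,x):=\big|\{\sigma\in\R:v(x+\sigma e)\ge t\}\big|,\qquad Q_e(\xi):=|\xi|^p-\tfrac12|\xi|^{p-2}(e\cdot\xi)^2 .
\]
Fix $0<\ep<1$. On each such line we define, for $a<s$ and $t\in\R$,
\[
\Gamma(a,s,t):=\int_{(a,s)\cap\{v>t\}}(1+\ep\chi)\,d\sigma-(s-a)-\frac\ep\delta(s-a)^2 .
\]
This is nonincreasing and right-continuous in $t$. Hence there is a unique function $w=w_\ep$ such that
\begin{equation}\label{defw}
w(s)>t\quad\Longleftrightarrow\quad v(s)>t,\ \mbox{ or }\ \Gamma(a,s,t)>0\mbox{ for some }a<s .
\end{equation}

\begin{prop}\label{stretch}
Suppose that $(\chi,e,\delta)$ is admissible. Then:
\begin{enumerate}
\item[(i)] $w_\ep\in\Wz$, $w_\ep\ge v$, and $\int(w_\ep-v)\le\ep\int|Dv|$;
\item[(ii)] for a constant $C$ depending only on $p$, $\delta$ and $\|D\chi\|_\infty$,
\[
\int|Dw_\ep|^p\le\int|Dv|^p+\ep\int\chi\,Q_e(Dv)+C\ep\int_{\{v>0\}}\big(\ell_e(v(x),x)+\ep\big)|Dv|^p\,dx;
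\]
\item[(iii)] if $v(b)>0$ and $v_s(b)<0$ at a point $b$ of a line, and $J$ is the component of $\{v>v(b)\}$ on this line whose right endpoint is $b$, then
\[
\liminf_{\ep\to0}\frac{w_\ep(b)-v(b)}\ep\ge|v_s(b)|\Big(\int_J\chi\,d\sigma-\frac{|J|^2}\delta\Big)_+ .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: elementary properties.} Suppose that $\Gamma(a,s,t)>0$. Then $s-a<\delta$, the interval $(a,s)$ meets $\supp\chi$, and the part of $(a,s)$ where $v\le t$ has length less than $\ep(s-a)$. Consequently
\[
v(s)\le w(s)\le\max_{[s-\ep\delta,s]}v\le v(s)+\int_{s-\ep\delta}^s|v_s|\,d\sigma ,
\]
which gives the two inequalities in (i). By \eqref{adm}, if $v$ has compact support in $\Omega$, then so does $w$. On each line the map $v\mapsto w$ preserves order and commutes with the addition of constants. It therefore does not increase distances in the supremum norm.

Next, if $v$ is Lipschitz with constant $\Lambda>0$, then $w$ is Lipschitz. Indeed, suppose that $w(x)>t$, and set
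\[
d:=|x-x'|,\quad k:=\delta\|D\chi\|_\infty,\quad t_1:=t-\Lambda d,\quad t_2:=t_1-\Lambda kd .
\]
We claim that $w(x')>t_2$. This is clear if $v(x')>t_2$. Otherwise $v(x)\le t$, so $\Gamma>0$ at level $t$ on some segment ending at $x$. On the translate of this segment which ends at $x'$, we have $\Gamma>-kd$ at level $t_1$. There $v$ takes a value larger than $t_1$ and the value $v(x')\le t_2$, so $t_2<v\le t_1$ on a set of length at least $kd$. Thus $\Gamma>0$ at level $t_2$, as claimed.

\medskip

In Steps 2--4 we assume that $v$ is of the following special form. In a fixed cube containing $\overline\Omega$, we have $v=\max\{P,0\}$, where $P$ is a polynomial which is negative in the cube outside a compact subset of $\Omega$. Outside the cube, $v=0$. On every line, each positive level of $v$ is then a finite set, and only finitely many positive levels are critical.

\medskip

\emph{Step 2: the level sets of $w$.} Fix a line and $t>0$. We call the points where $v=t$ \emph{roots}. A point $s$ with $w(s)=t$ is \emph{old} if $v(s)=t$, and \emph{new} if $v(s)<t$.

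Let $s$ be new. For each $t'\in(v(s),t)$ there is $a'\in(s-\delta,s)$ with $\Gamma(a',s,t')>0$. As $t'\to t$ these points stay away from $s$, because $v(s)<t$. The set of roots is finite, so in the limit we find $a<s$ with $\Gamma(a,s,t)\ge0$. By \eqref{defw},
\begin{equation}\label{opt}
\Gamma(a,s,t)=0=\max_{a'<s}\Gamma(a',s,t).
\end{equation}
We fix such an $a$ and call $(a,s)$ the \emph{window} of $s$. For $\sigma\in(a,s)$ we have
\[
\Gamma(a,\sigma,t)=\Gamma(a,s,t)-\Gamma(\sigma,s,t)+\frac{2\ep}\delta(\sigma-a)(s-\sigma)>0 .
\]
Hence $w>t$ in the window. It follows that windows contain no old points, and that the intervals $[a,s)$ belonging to distinct new points are disjoint. Every window contains a root, so $\{w=t\}$ is finite. By \eqref{opt}, the length $h:=s-a$ satisfies
\begin{equation}\label{hbound}
h\le\delta\quad\mbox{and}\quad h\le2\ell_e(t,x).
\end{equation}

\emph{Step 3: the gradient of $w$.} Suppose in addition that $t$ is not a critical level of $v$ on the line. Let $x=(s,y)$ be a point with $w(x)=t$ at which $w$ is differentiable. If $s$ is old, then $Dw(x)=Dv(x)$, since $w\ge v$.

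Let $s$ be new, with window $(a,s)$. By \eqref{opt}, $\Gamma$ does not increase when $a$ is moved to the right. So either $v(a)>t$, or else $a$ is a root with $v_s(a)>0$ and $\chi(a)\ge2h/\delta$. We now vary $(s,y,t)$, keeping $a$ fixed in the first case and letting it follow the root in the second. Then $\Gamma$ becomes a $C^1$ function $\widetilde\Gamma(s,y,t)$. By \eqref{defw} we have $\widetilde\Gamma(x',w(x'))\le0$ for $x'$ near $x$, with equality at $x$. Therefore
\begin{equation}\label{crit}
D_x\widetilde\Gamma+\widetilde\Gamma_t\,Dw=0\quad\mbox{at }x .
\end{equation}

To each root $z\in[a,s)$ we attach a weight $\mu_z\ge0$ and a vector $\xi_z\in\R\times e^\perp$:
\[
\mu_z:=\frac{1+\ep\chi(z)}{|v_s(z)|},\quad\xi_z:=\Big(\frac{|v_s(z)|}{1+\ep\chi(z)},\,D'v(z)\Big)\qquad\mbox{if }z>a,
\]
\[
\mu_a:=\frac{\ep(\chi(a)-2h/\delta)}{|v_s(a)|},\quad\xi_a:=\big(0,\,D'v(a)\big)\qquad\mbox{if $a$ is a root}.
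\]
Put $M:=\sum\mu_z>0$. Each root satisfies $z_t=1/v_s$ and $D'z=-D'v/v_s$. Hence $\widetilde\Gamma_t=-M$, and \eqref{crit} reads
\begin{equation}\label{gradw}
Mw_s=-1-\frac{2\ep h}\delta,\qquad MD'w=\sum_z\mu_zD'v(z)+\ep\int_{(a,s)\cap\{v>t\}}D'\chi\,d\sigma .
\end{equation}
The first component of $\sum\mu_z\xi_z$ is the number of roots in the window, which is at least one. Thus \eqref{gradw} gives
\[
M|Dw|\le\Big|\sum\mu_z\xi_z\Big|+C\ep h\le(1+C\ep h)\Big|\sum\mu_z\xi_z\Big| .
\]
Since $|w_s|\ge1/M$ and $h\le1$, Jensen's inequality yields
\begin{equation}\label{jensen}
\frac{|Dw|^p}{|w_s|}\le M|Dw|^p\le(1+C\ep h)\sum_z\mu_z|\xi_z|^p .
\end{equation}

\emph{Step 4: summation.} At a root $z$, write $\nu:=v_s/|Dv|$. For $z>a$, Taylor expansion in $\ep\chi$ gives
\[
\mu_z|\xi_z|^p\le\frac{|Dv|^p}{|v_s|}\big(1+\ep\chi(1-p\nu^2)+C\ep^2\big).
\]
For $z=a$ we have
\[
\mu_a|\xi_a|^p\le\frac{|Dv|^p}{|v_s|}\,\ep\chi\,(1-\nu^2)^{p/2}.
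\]
Both $1-p\nu^2$ and $(1-\nu^2)^{p/2}$ are at most $1-\nu^2/2$. By Step 2, a root which lies in a window is used only once. Any other root is used at most once as an old point, and at most once as the left endpoint of a window. Using \eqref{hbound} and \eqref{jensen}, we obtain
\begin{equation}\label{levelsum}
\sum_{\{w=t\}}\frac{|Dw|^p}{|w_s|}\le\sum_{\{v=t\}}\frac{|Dv|^p+\ep\chi Q_e(Dv)+C\ep(\ell_e+\ep)|Dv|^p}{|v_s|},
\end{equation}
provided that $t$ is not critical and $w$ is differentiable at each point of $\{w=t\}$.

Since $w$ is Lipschitz, on almost every line this proviso holds for almost every $t>0$. The finitely many critical levels correspond to finitely many points, so Step 3 also shows that $w_s\ne0$ a.e. in $\{w>0\}$. We integrate \eqref{levelsum} in $t$ and $y$ and apply the one-dimensional area formula on both sides. This proves (ii) for $v$ of the special form.

\medskip

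\emph{Step 5: general $v$.} Take nonnegative $\varphi_j\in C_0^\infty(\Omega)$ converging to $v$ in $\Wz$. Take polynomials $P_j$ within $1/j$ of $\varphi_j-2/j$ in the $C^1$ norm of the cube. The corresponding functions $v_j$ have the special form and converge to $v$ in $\Wz$. Along a subsequence they converge uniformly on almost every line, and by Step 1 the stretched functions $w_j$ converge to $w$ on these lines. The $w_j$ are bounded in $\Wz$ by Step 4, so $w\in\Wz$ and $\int|Dw|^p\le\liminf\int|Dw_j|^p$.

The lengths $\ell_e(v_j(x),x)$ formed with $v_j$ are at most the diameter of $\Omega$ where $v_j>0$. At almost every point where $v(x)>0$, their upper limit is at most $\ell_e(v(x),x)$. Moreover $|Dv_j|^p\to|Dv|^p$ in $L^1$, and $Dv=0$ a.e. on $\{v=0\}$. We may therefore pass to the limit in (ii).

\medskip

\emph{Step 6: proof of} (iii). Let $t=v(b)$ and $0<m<\int_J\chi-|J|^2/\delta$. Choose $a\in J$ such that $m':=\int_a^b\chi-(b-a)^2/\delta>m$. Since $v>t$ on $[a,b)$ and $v_s(b)<0$, the subset of $[a,b]$ where $v\le t+\ep m|v_s(b)|$ has length at most $\ep m+o(\ep)$. Hence
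\[
\Gamma\big(a,b,t+\ep m|v_s(b)|\big)\ge\ep(m'-m)-o(\ep)>0
\]
for small $\ep$. By \eqref{defw}, $w_\ep(b)>t+\ep m|v_s(b)|$.
\end{proof}

\section{The energy inequality}\label{energy}

\subsection{Statement of the main result}
Besides (f1), we require that for large $s$ the function $f$ be continuous in $x$ in a relative sense:
\begin{enumerate}
\item[(f2)] for each $\eta>0$ there are $\delta,S>0$ such that $f(s,z)\ge(1-\eta)f(s,x)$ whenever $s\ge S$ and $|x-z|\le\delta$.
\end{enumerate}
Given (f1), this is automatic if $f$ does not depend on $x$. It also holds if $f$ is a finite sum of products $a_i(x)f_i(s)$, with $a_i$ positive and continuous on $\overline\Omega$ and $f_i\ge0$.

\begin{thm}\label{main}
Assume (f1) and (f2). There are constants $\theta=\theta(\Omega)>0$, $L$ and $C$ such that every supersolution $u$ satisfies
\begin{equation}\label{mainineq}
\int_\Omega F(u,x)\,dx\le\frac{1-\theta}p\int_\Omega|Du|^p\,dx+C\Big(1+\max_{[0,L]\times\overline\Omega}|f|\Big).
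\end{equation}
The constants $L$ and $C$ depend only on $\Omega$, $p$, $\lambda$, $K$, and the numbers $\delta,S$ given by (f2) for one value $\eta=\eta(\Omega,p)$.
\end{thm}

Inequality \eqref{mainineq} is \eqref{intro-ineq} with $C_1=p/\theta$. The condition $\lambda>\lambda_1$ is sharp: if $f(s)=\lambda_1s^{p-1}$, all positive multiples of the first eigenfunction are solutions with zero action.

\subsection{Proof of Theorem \ref{main}}
Since $\Omega$ is Lipschitz, there are $\delta_0\in(0,1]$, finitely many functions $\chi_j\in C_0^\infty(\R^n)$ with $0\le\chi_j\le1$ and $\sum\chi_j=1$ on $\overline\Omega$, and open spherical caps $\Sigma_j\subset S^{n-1}$, such that $(\chi_j,e,\delta)$ is admissible for all $e\in\Sigma_j$ and $\delta\le\delta_0$. A cap is not contained in a hyperplane through the origin. So there is $\theta\in(0,1/2)$, depending only on the caps, such that
\begin{equation}\label{gain}
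\frac1{|\Sigma_j|}\int_{\Sigma_j}Q_e(\xi)\,de\le(1-2\theta)|\xi|^p\quad\mbox{for all }\xi\in\R^n .
\end{equation}
Fix $\eta\in(0,1)$ so small that
\begin{equation}\label{eta}
\frac{1-2\theta}p+3\eta\le(1-\eta)^2\,\frac{1-\theta}p ,
\end{equation}
and let $\delta\le\delta_0$ and $S$ be given by (f2). Let $0<T<L$, with $L\ge S$, be numbers to be chosen later. Let $v$ and $g\ge0$ be as in Lemma~\ref{lower}. Then
\begin{equation}\label{gcont}
g(t,z)\ge(1-\eta)g(t,x)\quad\mbox{for all }t\ge0\mbox{ and }|x-z|\le\delta .
\end{equation}
In Steps 1 and 2, the constants do not depend on $u$, $T$ or $L$.

\medskip

\noindent\emph{Step 1: one direction.} Fix $\chi=\chi_j$ and $e\in\Sigma_j$, and let $w_\ep$ be as in Proposition~\ref{stretch}. We test \eqref{low1} with $w_\ep-v\ge0$ and use the convexity of $|\xi|^p$ to get
\[
\int\big(g(v,x)-K\big)(w_\ep-v)\le\frac1p\int|Dw_\ep|^p-\frac1p\int|Dv|^p .
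\]
By parts (i) and (ii) of the proposition,
\[
\limsup_{\ep\to0}\int g(v,x)\frac{w_\ep-v}\ep\le\mathcal R,
\]
where
\[
\mathcal R:=\frac1p\int\chi Q_e(Dv)+C\int_{\{v>0\}}\ell_e(v(x),x)|Dv|^p+K\int|Dv| .
\]

On almost every line $v$ is absolutely continuous. Hence, for almost every $t>0$, it has a nonzero derivative at each point where $v=t$. For such $t$ the set $\{v>t\}$ is a finite union of intervals $J$, and their right endpoints $b_J$ are exactly the points where $v=t$ and $v_s<0$. Fatou's lemma, part (iii) and the area formula now give
\begin{equation}\label{sumJ}
\int_{e^\perp}\int_0^\infty\sum_Jg(t,b_J)\Big(\int_J\chi\,d\sigma-\frac{|J|^2}\delta\Big)_+dt\,dy\le\mathcal R .
\end{equation}

Let $C_0:=\delta^{-1}+\max_j\|D\chi_j\|_\infty$. For every $x\in J$ we have $|J|\le\ell_e(t,x)$, and so
\[
\Big(\int_J\chi\,d\sigma-\frac{|J|^2}\delta\Big)_+\ge|J|\,\big(\chi(x)-C_0\ell_e(t,x)\big)_+ .
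\]
If the right side is positive, then $|J|\le\delta$, and \eqref{gcont} applies with $z=b_J$. Averaging over $x\in J$, we deduce from \eqref{sumJ} that
\begin{equation}\label{onedir}
(1-\eta)\int_L^\infty\int_{\{v>t\}}g(t,x)\big(\chi(x)-C_0\ell_e(t,x)\big)_+\,dx\,dt\le\mathcal R .
\end{equation}

\noindent\emph{Step 2: averaging over directions.} Let $V(t):=|\{v\ge t\}|$. In polar coordinates centered at $x$,
\[
\int_{S^{n-1}}\ell_e(t,x)\,de=2\int_{\{v\ge t\}}|z-x|^{1-n}\,dz\le C\,V(t)^{1/n}.
\]
We average \eqref{onedir} over $e\in\Sigma_j$, sum over $j$, and use \eqref{gain}. This gives a constant $C_*$ such that
\begin{multline}\label{averaged}
(1-\eta)\big(1-C_*V(L)^{1/n}\big)_+\int_L^\infty\int_{\{v>t\}}g(t,x)\,dx\,dt\\
\le\frac{1-2\theta}p\int|Dv|^p+C_*\int_{\{v>0\}}V(v)^{1/n}|Dv|^p+C_*\int|Dv| .
\end{multline}

\noindent\emph{Step 3: choice of the levels.} Since $v\le u$, Lemma~\ref{measure} lets us fix $T$, independently of $u$ and $L$, so that $C_*V(T)^{1/n}\le\eta$. We then fix $L>\max\{T,S\}$ so that $C_*|\Omega|^{1/n}T/L\le\eta$. Splitting the integral at the level $T$ and using \eqref{low3}, we find
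\[
C_*\int_{\{v>0\}}V(v)^{1/n}|Dv|^p\le2\eta\int|Dv|^p .
\]
Also $C_*\int|Dv|\le\eta\int|Dv|^p+C$ by Young's inequality. Thus \eqref{averaged} and \eqref{eta} imply
\[
\int_L^\infty\int_{\{v>t\}}g(t,x)\,dx\,dt\le\frac{1-\theta}p\int|Dv|^p+C .
\]
For $t\ge L$ we have $\{v>t\}=\{u>t\}$ and $g\ge f$. So the left side is at least $\int F(u,x)-L|\Omega|\max_{[0,L]\times\overline\Omega}|f|$. Together with \eqref{low2}, this proves \eqref{mainineq}.\qed

\section{The Dirichlet problem}\label{appl}

\subsection{Existence of positive solutions}
We add two hypotheses, in which the limits are uniform in $x$:
\begin{enumerate}
\item[(f3)] $\displaystyle-\infty<\liminf_{s\searrow0}s^{1-p}f(s,x)\le\limsup_{s\searrow0}s^{1-p}f(s,x)<\lambda_1$;
\item[(f4)] if $p<n$, then $s^{1-p^*}f(s,x)\to0$ as $s\to\infty$, where $p^*:=np/(n-p)$; if $p=n$, then $\exp(-bs^{n/(n-1)})f(s,x)\to0$ as $s\to\infty$, for every $b>0$.
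\end{enumerate}
Condition (f4) is void if $p>n$. For $p=2<n$ and $f=f(s)$ continuous, (f1)--(f4) amount to \eqref{modelf}. By a \emph{positive solution} we mean a positive weak solution of \eqref{princ} in $\Wz\cap L^\infty(\Omega)$.

\begin{thm}\label{exist}
Assume (f1)--(f4). Then \eqref{princ} has a positive solution. Moreover, for every $c\in\R$ the set of positive solutions with $I(u)\le c$ is compact in $\Wz\cap C(\overline\Omega)$. In particular, there is a positive solution of least action.
\end{thm}

\begin{proof}
Fix $q>p$, with $q<p^*$ if $p<n$. For large $k$ define
\[
f_k(s,x):=\begin{cases}0&\mbox{if }s<0,\\ f(s,x)&\mbox{if }0\le s\le k,\\ (s/k)^{q-1}f(k,x)&\mbox{if }s>k.\end{cases}
\]
Let $F_k$ and $I_k$ be the corresponding primitive and action. After decreasing $\lambda>\lambda_1$ slightly, we may assume that $f(k,x)\ge\lambda k^{p-1}$ for all large $k$. Then the $f_k$ satisfy (f1) with the same constants. For $k\ge S$ they also satisfy the inequality in (f2) with the same $\eta$, $\delta$ and $S$.

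Each $f_k$ has subcritical power growth, and $qF_k(s,x)\le sf_k(s,x)+C_k$. Hence $I_k$ satisfies the Palais--Smale condition. By (f3), $I_k$ is bounded below by a positive constant on each sufficiently small sphere about the origin. If $\varphi_1>0$ is the first eigenfunction, with $\int\varphi_1^p=1$, then
\[
I_k(\tau\varphi_1)\le-\frac{\lambda-\lambda_1}p\,\tau^p+K\tau\int\varphi_1\quad\mbox{for all }\tau\ge0 .
\]
The mountain pass theorem \cite{AR} gives a critical point $u_k$ with $0<I_k(u_k)\le C$, where $C$ does not depend on $k$. Testing with its negative part shows that $u_k\ge0$, and $u_k$ is bounded because $f_k$ has subcritical power growth. For $k\ge L$ we have $f_k=f$ on $[0,L]\times\overline\Omega$, so Theorem~\ref{main} gives
\begin{equation}\label{W1p}
\int_\Omega|Du_k|^p\le C\quad\mbox{uniformly in }k .
\end{equation}

We claim that the $u_k$ are uniformly bounded. For $p>n$ this is Morrey's inequality. For $p\le n$ it suffices, by the standard $L^\infty$ estimate \cite{Se}, to bound $f_k(u_k,x)$ in $L^r$ for some $r>n/p$. If $p=n$, such a bound follows from \eqref{W1p}, (f4) and Trudinger's exponential inequality.

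If $p<n$, fix $\beta>0$ so large that $m:=p^*(1+\beta/p)>(p^*-1)n/p$. For each $\ep>0$, (f4) gives $|f_k(s,x)|\le\ep s^{p^*-1}+C_\ep$ for all $s\ge0$ and all sufficiently large $k$. We test with $u_k^{1+\beta}$ and use the inequalities of Sobolev and H\"older:
\[
c_\beta\|u_k\|_m^{p+\beta}\le\ep\|u_k\|_{p^*}^{p^*-p}\|u_k\|_m^{p+\beta}+C_\ep\|u_k\|_m^{1+\beta}.
\]
By \eqref{W1p} we can fix $\ep$ so that the first term on the right is absorbed. Then $u_k$ is bounded in $L^m$, and we may take $r=m/(p^*-1)$. This proves the claim.

For large $k$ we thus have $u_k\le k$, so $u_k$ solves \eqref{princ}. It is not identically zero, and by (f3) and the Harnack inequality \cite{T} it is positive.

The same argument, applied to $f$ itself, bounds the positive solutions with $I(u)\le c$ in $\Wz\cap L^\infty(\Omega)$. They are then precompact in $C(\overline\Omega)$, by the global H\"older estimate in Lipschitz domains, and hence in $\Wz$, by the equation. By (f3) there is $s_1>0$ such that $f(s,x)<\lambda_1s^{p-1}$ for $0<s\le s_1$. Testing with $u$ shows that every positive solution has $\max u>s_1$. So a limit of positive solutions is again a positive solution, and the remaining assertions follow.
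\end{proof}

For $p<n$, the limit in (f4) cannot be replaced by boundedness, since the critical power has no positive solution in a ball. We do not know whether Theorem~\ref{exist} remains true without (f2), or in arbitrary bounded domains.

\subsection{Extremal solutions}
Let $f:[0,\infty)\to(0,\infty)$ be continuous and nondecreasing, with $s^{1-p}f(s)\to\infty$ as $s\to\infty$. Consider
\begin{equation}\label{gelfand}
-\Delta_pu=\mu f(u)\quad\mbox{in }\Omega,\qquad u\in\Wz .
\end{equation}
Let $\mu^*\in(0,\infty)$ be the supremum of the $\mu$ for which there is a bounded positive solution. Monotone iteration gives, for $0<\mu<\mu^*$, a smallest such solution $u_\mu$, which increases with $\mu$; see for instance \cite{BV,CS}. The \emph{extremal solution} is $u^*:=\lim_{\mu\nearrow\mu^*}u_\mu$.

\begin{thm}\label{extremal}
For every $n\ge2$, $p>1$ and bounded Lipschitz domain $\Omega$, we have $u^*\in\Wz$, and $u^*$ is a weak solution of \eqref{gelfand} with $\mu=\mu^*$.
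\end{thm}

\begin{proof}
Replace $f(s)$ by $f(\min\{s_+,u_\mu(x)\})$, and let $z$ minimize the resulting action, which is coercive on $\Wz$. By comparison, $0<z\le u_\mu$. So $z$ solves \eqref{gelfand}, and $z=u_\mu$ by minimality. Hence the action of $u_\mu$ is at most that of the zero function, which is zero.

For $\mu^*/2\le\mu<\mu^*$, the functions $\mu f$ satisfy (f1) and (f2) with the same constants. Theorem~\ref{main} therefore bounds $u_\mu$ in $\Wz$, and $u_\mu$ converges weakly to $u^*$. Since
\[
\int|Du_\mu|^{p-2}Du_\mu\cdot D(u^*-u_\mu)=\mu\int f(u_\mu)(u^*-u_\mu)\ge0,
\]
H\"older's inequality gives $\|Du_\mu\|_p\le\|Du^*\|_p$. So the convergence is strong. We pass to the limit in \eqref{gelfand}, using monotone convergence on the right side.
\end{proof}

\section{Failure of a priori bounds}\label{counter}

Let $1<p<n$. We put $\alpha:=(n-p)/(p-1)$ and $\sigma^*:=n/\alpha$. The number $\sigma^*=n(p-1)/(n-p)$ is the critical exponent for supersolutions in exterior domains \cite{AS}, and $\sigma^*<p^*-1$.

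\begin{thm}\label{nobound}
Let $p-1<\sigma<\sigma^*$, and let $\omega(s)\to\infty$ as $s\to\infty$. There is an increasing continuous function $f$, locally Lipschitz on $(0,\infty)$, such that
\[
f(s)=s^\sigma\ \mbox{ for }0\le s\le1,\qquad cs^\sigma\le f(s)\le\omega(s)s^{\sigma^*}\ \mbox{ for large }s,
\]
with $c>0$, and such that the Dirichlet problem for $-\Delta_pu=f(u)$ in the unit ball has positive solutions $u_k$ with $\max u_k\to\infty$.
\end{thm}

With $\omega(s)=\log s$, this function satisfies (f1)--(f4). By Theorem~\ref{exist}, the actions of the $u_k$ tend to infinity.

\begin{proof}
We start from $f_0(s)=s^\sigma$ and $s_0=1$. Suppose that $f_k$ has been constructed, and that $f_k(s)=c_ks^\sigma$ for $s\ge s_k$, with $c_k\ge1$. Then $f_k(s)\le C_ks^\sigma$ for all $s\ge0$.

We first find a singular solution. Solve the radial equation $-\Delta_pv=f_k(v)$ for $r<1$, starting from $v(1)=0$ and $v'(1)<0$. We choose the slope so that the flux $m(r):=r^{n-1}|v'(r)|^{p-1}$ has $m(1)=2m_0$. As long as $v'<0$, we have $v\le Cm_0^{1/(p-1)}r^{-\alpha}$. Hence, if $m_0$ is fixed small enough,
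\[
0\le m(1)-m(r)\le C\,C_k\,m_0^{\sigma/(p-1)}\int_0^1\tau^{n-1-\alpha\sigma}\,d\tau\le m_0 .
\]
Thus $v$ exists on $(0,1]$ and $m_0\le m\le2m_0$. For $R\le1/2$, the height $H:=v(R)$ is comparable to $m_0^{1/(p-1)}R^{-\alpha}$, with constants depending only on $n$ and $p$.

Next we cap the singularity. With $p':=p/(p-1)$, let
\[
\rho(r):=f_k(H)+A\big(1-(r/R)^{p'}\big),\quad\mbox{where $A$ is defined by}\quad\int_0^Rr^{n-1}\rho\,dr=m(R).
\]
Since $R^nf_k(H)\to0$ as $R\to0$, for small $R$ both $A$ and $\rho(0)$ are positive and comparable to $m_0R^{-n}$. Let $u_{k+1}=v$ for $r\ge R$, and in $B_R$ let $u_{k+1}$ be the radial solution of $-\Delta_pu=\rho$ with boundary value $H$. The fluxes match, so $u_{k+1}$ is $C^1$. It is strictly decreasing, and
\[
s_{k+1}:=u_{k+1}(0)\le H+C\big(\rho(0)R^p\big)^{1/(p-1)}\le C_1H,\qquad C_1=C_1(n,p).
\]
Define $f_{k+1}:=f_k$ on $[0,H]$, and
\[
f_{k+1}(u_{k+1}(r)):=\rho(r)\ \mbox{ for }0\le r\le R,\qquad f_{k+1}(s):=\rho(0)(s/s_{k+1})^\sigma\ \mbox{ for }s\ge s_{k+1}.
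\]
This function is continuous and increasing. It is locally Lipschitz on $(0,\infty)$, because $\rho'/u_{k+1}'$ is bounded on $(0,R)$.

Finally, $\rho(0)$ is comparable to $H^{\sigma^*}$, with constants independent of $R$. We may therefore choose $R$ so small that $H\ge s_k+1$, $c_{k+1}:=\rho(0)s_{k+1}^{-\sigma}\ge1$, and $f_{k+1}(s)\le\omega(s)s^{\sigma^*}$ for all $s\ge H$. On $[H,s_{k+1}]$ we have $f_{k+1}(s)\ge H^\sigma\ge(s/C_1)^\sigma$.

Since $f_{k+1}=f_k$ on $[0,s_k]$ and $s_k\to\infty$, the limit $f:=\lim f_k$ exists and has the stated properties. Each $u_k$ solves $-\Delta_pu_k=f(u_k)$, vanishes on the unit sphere, and has maximum $s_k$.
\end{proof}

\end{document}
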